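\documentclass[parskip=half]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\Re}{\operatorname{Re}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assu}[theorem]{Assumption}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title{Extrapolated elliptic regularity in the Bergman metric and application to the $L^p$ problem for the Bergman projection}
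\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Bergman projection of every bounded convex domain in $\C^n$ is bounded on $L^p$ for all $p$ in an interval around $2$ which depends only on $n$. The $\dbar$-equation for $(0,1)$-forms is solvable in $L^p$ in the same range. Neither boundary regularity nor finite type is assumed. The proof extrapolates the $L^2$ theory of the complex Laplacian of the Bergman metric by Sneiberg's theorem, and it gives a necessary and sufficient condition on all uniformly squeezing domains. Two constructions delimit the result. There is a smooth convex domain whose Bergman projection is unbounded for large $p$. There are also pseudoconvex domains in $\C^3$ with real analytic boundary whose Bergman projection is bounded only for $p=2$, and for each $p>2$ one of them admits no $L^p$ estimate for $\dbar$.
\end{abstract}

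\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain. Let $P$ be its Bergman projection, the orthogonal projection of $L^2(\Omega)$ onto the subspace $A^2(\Omega)$ of holomorphic functions. Consider the estimate
\begin{equation}\label{eq:P}
\|Pu\|_{L^p(\Omega)}\le C\|u\|_{L^p(\Omega)}
\end{equation}
and, for $(0,1)$-forms $f$, the property
\begin{equation}\label{eq:dbar}
f\in L^p(\Omega),\ \dbar f=0\quad\implies\quad f=\dbar u\ \text{ with }\ \|u\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}.
\end{equation}
For $p=2$ the first is trivial and the second is H\"ormander's theorem. The \emph{$L^p$ problem} asks for which domains they persist when $p\neq2$; see the survey~\cite{ZeySurvey}.

Estimate~\eqref{eq:P} holds for all $p\in(1,\infty)$ on strongly pseudoconvex domains~\cite{PS,LS}, on pseudoconvex domains of finite type in $\C^2$~\cite{NRSW}, and on smooth convex or lineally convex domains of finite type~\cite{MS,CD}. It holds in an interval around $2$ on simply connected planar domains~\cite{Hed} and on the Lie ball~\cite{BB}. The counterexamples that we know of, for~\eqref{eq:P} in~\cite{Bar,BS,Zey,EM} and for~\eqref{eq:dbar} in~\cite{Sib,FS}, are nonpseudoconvex, nonsmooth, or of infinite type.

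This leaves two natural classes: convex domains without a type condition, and domains of finite type without a convexity condition. To our knowledge it was undecided for both whether~\eqref{eq:P} must hold for even one $p\ne2$, and for smooth domains of either class whether it must hold for all $p$. On smooth convex domains without a type condition, \eqref{eq:dbar} is known in $\C^2$~\cite{Pol}, and we know of no such result in higher dimension. We prove the following.

\begin{itemize}
\item There is $\delta_n>0$ such that~\eqref{eq:P} and~\eqref{eq:dbar} hold on \emph{every} bounded convex or $\C$-convex domain in $\C^n$ whenever $|\frac1p-\frac12|\le\delta_n$ (Theorem~\ref{thm:convex}). This is the main result.
\item A restriction on $p$ in~\eqref{eq:P} is necessary even for smooth convex domains (Proposition~\ref{prop:smooth}).
\item Finite type is no substitute for convexity. On
\[
\bigl\{|w|^2+|z_1^3-z_2^3|^2+|z_1|^{12}<1\bigr\}\subset\C^3
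\]
estimate~\eqref{eq:P} fails for every $p\neq2$. For each $p>2$, property~\eqref{eq:dbar} fails on a domain of the same kind (Theorem~\ref{thm:analytic}).
\end{itemize}

The main result is obtained by the extrapolation method of Meinlschmidt and Rehberg~\cite{MR}. They place a known elliptic isomorphism at an interior point of an interpolation scale, use a multiplier condition to keep the operator bounded along the scale, and apply a quantitative form of Sneiberg's theorem~\cite{Sn,ABES} to move the isomorphism with uniform constants. We apply this to the complex Laplacian of the Bergman metric. Two ingredients make that possible:

\begin{enumerate}[(i)]
\item The isomorphism for $p=2$ follows from the estimate of Donnelly and Fefferman~\cite{DF}, in the form given by Gromov~\cite{Gro}.
\item However rough the boundary of a convex domain is, its Bergman metric has bounded geometry, and this provides the interpolation scale. The underlying affine rescaling goes back to Frankel~\cite{Fra}; see also~\cite{NPZ,Yeu}. The idea of basing the analysis of $\dbar$ on bounded geometry and on a potential with bounded gradient is due to Zimmer~\cite{Zim,Zim2}, who developed it in $L^2$.
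\end{enumerate}

On manifolds of bounded geometry it is a known principle that invertibility on $L^2$ spreads to nearby $L^p$; see~\cite{Tay,Kor}. Small weights were used by Berndtsson and Charpentier~\cite{BC} to prove $L^2$ Sobolev estimates for $P$, and Chen~\cite{Chen} obtained higher integrability of the Bergman kernel from weighted estimates. For~\eqref{eq:P}, exponent and weight must move together, as we explain next.

\subsubsection*{Motivation: Lebesgue measure as a weight}

Let $K$ be the Bergman kernel on the diagonal and $g$ the Bergman metric. Identify a function $u$ with the form $U=u\,\mathrm dz_1\wedge\dots\wedge\mathrm dz_n$. On the domains considered here,
\[
\|u\|_{L^p(\Omega)}\approx\bigl\|K^{\frac12-\frac1p}|U|_g\bigr\|_{L^p(\mathrm dV_g)}.
\]
For $p=2$ the weight disappears. Hence Kohn's formula $P=1-\dbar^*\Box^{-1}\dbar$ may be used with the operators of $g$, for which there are no boundary conditions. For $p\ne2$ the weight degenerates at $\partial\Omega$, but its exponent tends to zero as $p\to2$. The spaces $L^p(\Omega)$ therefore lie on a line through the Hilbert space case in a scale of weighted spaces. The operator $\Box$ is bounded along this line if $\log K$ is Lipschitz continuous for $g$. This condition takes the place of the multiplier condition of~\cite{MR}, and it turns out to be necessary as well.

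\subsection*{Outline}

Section~\ref{sec:prelim} introduces the geometry, the spaces and the operators. The extrapolated isomorphism is proved in Section~\ref{sec:extra} (Theorem~\ref{thm:extra}). In Section~\ref{sec:bergman} we apply it to the $L^p$ problem and then give the two counterexamples, which are direct constructions and do not use extrapolation.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Omega\subset\C^n$ is a bounded domain, $B_r$ is the Euclidean ball of radius $r$ about $0$, and $\D$ is the unit disc. Norms $\|\cdot\|_p$ of functions refer to Lebesgue measure. We write $\|P\|_p$ for the best constant in~\eqref{eq:P} over $u\in L^2\cap L^p$. By duality, $\|P\|_p=\|P\|_{p'}$ for $1<p<\infty$.

Let $K(z,w)$ be the Bergman kernel and $K(z):=K(z,z)$. The Bergman metric is $|X|_g^2=\sum\partial_j\dbar_k\log K(z)\,X_j\overline{X_k}$, with distance $d_g$ and open balls $B_g(z,t)$. We recall the classical formulas
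\begin{equation}\label{eq:extremal}
K(z)=\sup_h|h(z)|^2,\qquad |X|_g^2=\frac1{K(z)}\sup_{h(z)=0}|h'(z)X|^2,
\end{equation}
where $h$ ranges over the unit ball of $A^2(\Omega)$.

\subsection{Assumptions}

The following assumption is in force in this section and the next. Implicit constants in these sections depend only on $n$ and $M$.

\begin{assu}[Geometry]\label{ass:geo}
There is $M\ge1$ with the following property. For each $\zeta\in\Omega$ there is an injective holomorphic map $\Phi_\zeta\colon B_1\to\Omega$ with $\Phi_\zeta(0)=\zeta$ such that, with $J_\zeta:=\det\Phi_\zeta'$,
\begin{equation}\label{eq:geo}
|J_\zeta(0)|^2K(\zeta)\ge\frac1M,\qquad|\Phi_\zeta'(0)X|_g^2\ge\frac{|X|^2}M\quad(X\in\C^n).
\end{equation}
\end{assu}

We set
\[
K_\zeta(z,w):=J_\zeta(z)K\bigl(\Phi_\zeta(z),\Phi_\zeta(w)\bigr)\overline{J_\zeta(w)},\qquad
\Lambda:=\sup_\Omega|\partial\log K|_g\in(0,\infty].
\]
Finiteness of $\Lambda$ will be assumed explicitly where it is needed.

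\begin{lemma}\label{lem:charts}
There are $r\in(0,\frac12)$ and $L\ge1$, depending only on $n$ and $M$, such that the following holds for all $\zeta\in\Omega$.
\begin{enumerate}[(i)]
\item $\Re K_\zeta\ge\frac1{2M}$ on $B_r\times B_r$. Each derivative of $\log K_\zeta(z,z)$ is bounded on $B_r$ in terms of $n$, $M$ and its order.
\item $L^{-1}|X|\le|\Phi_\zeta'(z)X|_g\le L|X|$ for $z\in B_r$ and $X\in\C^n$.
\item $B_g(\zeta,t/L)\subset\Phi_\zeta(B_t)\subset B_g(\zeta,Lt)$ for $0<t\le r$.
\end{enumerate}
Moreover, $g$ is complete and $\det g\approx K$ on $\Omega$.
\end{lemma}

\begin{proof}
Since $\Phi_\zeta$ is injective, $h\mapsto J_\zeta\cdot h\circ\Phi_\zeta$ is a contraction from $A^2(\Omega)$ to $A^2(B_1)$. Thus~\eqref{eq:extremal} gives
\begin{equation}\label{eq:upper}
K_\zeta(z,z)\le K_{B_1}(z,z).
\end{equation}
By the Cauchy--Schwarz inequality, $K_\zeta$ is bounded on $B_{3/4}\times B_{3/4}$. It is holomorphic in $(z,\bar w)$, so Cauchy's estimates bound all its derivatives on $B_{1/2}\times B_{1/2}$. As $K_\zeta(0,0)\ge1/M$, we obtain (i) for small $r$.

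The function $\log|J_\zeta|^2$ is pluriharmonic, so $\log K_\zeta(z,z)$ is a potential of $\Phi_\zeta^*g$. Hence (ii) follows from (i) and~\eqref{eq:geo} after decreasing $r$. By (ii), a curve from $\zeta$ which leaves $\Phi_\zeta(B_t)$ has length at least $t/L$, and the image of a radius of $B_t$ has length at most $Lt$. This is (iii). In particular all $g$-balls of radius $r/L$ are relatively compact, so $g$ is complete. Finally, $|J_\zeta(0)|^2\det g(\zeta)\approx1$ by (ii), and $|J_\zeta(0)|^2K(\zeta)\approx1$ by~\eqref{eq:geo} and~\eqref{eq:upper}.
\end{proof}

\subsection{Function spaces}

Put $\rho:=r/(8L^2)$ and choose a maximal family $(\zeta_i)$ of points with mutual $g$-distances at least $\rho/L$. It is countable. Write $\Phi_i:=\Phi_{\zeta_i}$ and $U_i:=\Phi_i(B_{2\rho})$. By maximality and Lemma~\ref{lem:charts}, the sets $\Phi_i(B_\rho)$ cover $\Omega$.

Call $i$ and $j$ \emph{neighbours} if $U_i\cap U_j\ne\emptyset$. In that case $d_g(\zeta_i,\zeta_j)<4L\rho\le1$ and
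\[
\Phi_j(B_{4\rho})\subset B_g(\zeta_i,8L\rho)\subset\Phi_i(B_r).
\]
So $\Phi_i^{-1}\circ\Phi_j$ maps $B_{4\rho}$ holomorphically into $B_r$. Its derivatives are uniformly bounded on $B_{3\rho}$, and its differential is bounded below by $L^{-2}$. The points $\Phi_i^{-1}(\zeta_j)\in B_r$ have mutual Euclidean distances at least $\rho/L^2$. Hence each index has a uniformly bounded number of neighbours.

Fix $\chi\in C_c^\infty(B_{2\rho})$ with $0\le\chi\le1$ and $\chi=1$ on $B_\rho$, and set
\[
\chi_i:=\frac{\chi\circ\Phi_i^{-1}}{\bigl(\sum_j(\chi\circ\Phi_j^{-1})^2\bigr)^{1/2}}.
\]
Then $\sum_i\chi_i^2=1$, and the functions $\chi_i\circ\Phi_i$ have uniformly bounded derivatives of each order.

\begin{definition}[Weights]
For a continuous function $\psi\colon\Omega\to\R$ let
\[
[\psi]:=\sup\bigl\{|\psi(z)-\psi(w)|\colon d_g(z,w)\le1\bigr\}.
\]
The pair $(p,\psi)$ is \emph{admissible} if $\frac43\le p\le4$ and $[\psi]\le1$.
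\end{definition}

\begin{definition}[Weighted Sobolev spaces]
Let $(p,\psi)$ be admissible and $m\in\{-1,0,1\}$. Let $H^{m,p}$ be the Bessel potential space of $(n,q)$-forms on $\C^n$, and let $\ell^{m,p}_\psi$ be the space of sequences $(v_i)$ in $H^{m,p}$ with finite norm
\[
\Bigl(\sum_ie^{p\psi(\zeta_i)}\|v_i\|_{H^{m,p}}^p\Bigr)^{1/p}.
\]
For an $(n,q)$-form $u$ on $\Omega$ with distributional coefficients put $\cE u:=(\Phi_i^*(\chi_iu))_i$. We define $X^{m,p}_\psi$ as the space of all $u$ with $\cE u\in\ell^{m,p}_\psi$, normed by $\|\cE u\|$. The degree $q$ is suppressed in the notation.
\end{definition}

The $U_i$ have bounded overlap, and $|\psi-\psi(\zeta_i)|\le1$ on $U_i$. Thus Lemma~\ref{lem:charts} gives
\begin{equation}\label{eq:X0}
\|u\|_{X^{0,p}_\psi}\approx\Bigl(\int_\Omega e^{p\psi}|u|_g^p\dd V_g\Bigr)^{1/p}.
\end{equation}

\begin{proposition}[Interpolation]\label{prop:interpol}
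The spaces $X^{m,p}_\psi$ are Banach spaces in which smooth compactly supported forms are dense. Let $(p_0,\psi_0)$ and $(p_1,\psi_1)$ be admissible and $\theta\in(0,1)$. Set $\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1}$ and $\psi=(1-\theta)\psi_0+\theta\psi_1$. Then
\[
\bigl[X^{m,p_0}_{\psi_0},X^{m,p_1}_{\psi_1}\bigr]_\theta=X^{m,p}_\psi,
\]
with constants of equivalence depending only on $n$ and $M$.
\end{proposition}

\begin{proof}
Define $\cR(v_j):=\sum_j\chi_j\,(\Phi_j^{-1})^*v_j$, so that $\cR\cE u=u$. The $(i,j)$ entry of $\cE\cR$ is the map
\[
v\mapsto\Phi_i^*\bigl(\chi_i\chi_j\,(\Phi_j^{-1})^*v\bigr).
\]
It vanishes unless $i$ and $j$ are neighbours. For neighbours it consists of a cut-off and a change of variables with uniform bounds. It is therefore uniformly bounded on $H^{m,p}$, by duality if $m=-1$. Neighbours also satisfy $|\psi(\zeta_i)-\psi(\zeta_j)|\le1$.

Consequently $\cE\cR$ is a uniformly bounded projection on $\ell^{m,p}_\psi$, and $\cE$ maps $X^{m,p}_\psi$ isometrically onto its range. This proves completeness. Density follows by applying $\cR$ to finite sequences of test forms.

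Applied to each entry, $(1-\Delta)^{m/2}$ identifies $\ell^{m,p}_\psi$ with a weighted $L^p$ space over countably many copies of $\C^n$. For these spaces the interpolation formula is the Stein--Weiss theorem~\cite[Thm.~5.5.3]{BL}. It passes to $X^{m,p}_\psi$ by interpolating $\cE$ and $\cR$.
\end{proof}

\subsection{Operators}

\begin{definition}[Complex Laplacian]
Let $\dbar^*$ be the formal adjoint of $\dbar$ with respect to $g$, and let $\Box:=\dbar\dbar^*+\dbar^*\dbar$. These operators act on $(n,q)$-forms in the sense of distributions.
\end{definition}

We have $\dbar\Box=\Box\dbar$, and the principal symbol of $\Box$ is a positive multiple of $|\xi|_g^2$ times the identity. By Lemma~\ref{lem:charts}, in the charts $\Phi_i$ the coefficients of all three operators are uniformly bounded on $B_r$ together with their derivatives, and $\Box$ is uniformly elliptic there.

\begin{lemma}\label{lem:operators}
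Let $(p,\psi)$ be admissible.
\begin{enumerate}[(i)]
\item For $m=0,1$, the operators $\dbar$ and $\dbar^*$ map $X^{m,p}_\psi$ into $X^{m-1,p}_\psi$ with norm $\lesssim1$. Hence $\Box$ maps $X^{1,p}_\psi$ into $X^{-1,p}_\psi$ with norm $\lesssim1$.
\item If $u\in X^{0,p}_\psi$ and $\Box u=0$, then $u\in X^{1,p}_\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) write $\chi_i\dbar u=\sum_j\chi_i\dbar(\chi_j\cdot\chi_ju)$, where $j$ runs over the neighbours of $i$, and argue as for $\cE\cR$. The same applies to $\dbar^*$. For (ii), interior elliptic regularity gives $\|\Phi_i^*(\chi_iu)\|_{H^{1,p}}\lesssim\|\Phi_i^*u\|_{L^p(B_{2\rho})}$. Sum the $p$-th powers with their weights and use~\eqref{eq:X0}.
\end{proof}

\section{Extrapolation of elliptic regularity}\label{sec:extra}

We begin with the two quoted results on which the argument rests. The first is needed only at the midpoint of the scale.

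\begin{theorem}[{Quantitative Sneiberg theorem, \cite[Appendix]{ABES}}]\label{thm:sneiberg}
Let $(X_0,X_1)$ and $(Y_0,Y_1)$ be Banach couples with complex interpolation spaces $X_\theta$ and $Y_\theta$. Let a linear operator $A$ map $X_j$ into $Y_j$ with norm at most $\beta$ for $j=0,1$. Suppose that $A\colon X_{1/2}\to Y_{1/2}$ has an inverse of norm at most $1/\kappa$. If
\[
\bigl|\theta-\tfrac12\bigr|\le\frac{\kappa}{12\kappa+24\beta},
\]
then $A\colon X_\theta\to Y_\theta$ has an inverse of norm at most $8/\kappa$. The two inverses agree on $Y_\theta\cap Y_{1/2}$.
\end{theorem}

Let $(\cdot,\cdot)_g$ be the $L^2$ inner product of forms with respect to $g$, and put
\[
\mathfrak a(u,v):=(\dbar u,\dbar v)_g+(\dbar^*u,\dbar^*v)_g.
\]

\begin{proposition}[{\cite{DF}, \cite[Thm.~1.4.A]{Gro}}]\label{prop:gap}
Suppose that the K\"ahler form of a complete K\"ahler manifold of dimension $n$ equals $\mathrm d\eta$ with $\eta$ bounded. Then
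\[
(u,u)_g\le C(n)\sup|\eta|_g^2\;\mathfrak a(u,u)
\]
for all smooth compactly supported forms $u$ of total degree different from $n$.
\end{proposition}

This gives the isomorphism from which we extrapolate.

\begin{lemma}\label{lem:hilbert}
Let $\Lambda<\infty$ and $1\le q\le n$. On $(n,q)$-forms, $\Box\colon X^{1,2}_0\to X^{-1,2}_0$ is an isomorphism. The norm of its inverse is bounded in terms of $n$, $M$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $u$ be a test form. G\aa rding's inequality in the chart $\Phi_i$ and the product rule yield
\[
\|\Phi_i^*(\chi_iu)\|_{H^{1,2}}^2\lesssim\mathfrak a(\chi_iu,\chi_iu)+(\chi_iu,\chi_iu)_g
\lesssim\int_{U_i}\bigl(|\dbar u|_g^2+|\dbar^*u|_g^2+|u|_g^2\bigr)\dd V_g.
\]
Proposition~\ref{prop:gap} applies with $\eta$ a constant multiple of $i(\dbar-\partial)\log K$. Summing over $i$, we find
\[
\|u\|_{X^{1,2}_0}^2\lesssim(1+\Lambda^2)\,\mathfrak a(u,u).
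\]
By Lemma~\ref{lem:operators} and density, $\mathfrak a$ is bounded and coercive on $X^{1,2}_0$. In particular $\Box$ is injective there.

For $f\in X^{-1,2}_0$ and a test form $v$ we have $(f,v)_g=\sum_i(\chi_if,\chi_iv)_g$, whence $|(f,v)_g|\lesssim\|f\|_{X^{-1,2}_0}\|v\|_{X^{1,2}_0}$. The Lax--Milgram lemma now provides $u\in X^{1,2}_0$ with $\Box u=f$ and the stated bound.
\end{proof}

\begin{theorem}[Extrapolated regularity]\label{thm:extra}
Let $\Lambda<\infty$. There are $\eps\in(0,\frac14)$ and $C$, depending only on $n$, $M$ and $\Lambda$, with the following property. If $1\le q\le n$,
\[
\Bigl|\frac1p-\frac12\Bigr|\le\eps\qquad\text{and}\qquad[\psi]\le\eps,
\]
then $\Box\colon X^{1,p}_\psi\to X^{-1,p}_\psi$ is an isomorphism on $(n,q)$-forms. Its inverse has norm at most $C$ and agrees on $X^{-1,p}_\psi\cap X^{-1,2}_0$ with the inverse from Lemma~\ref{lem:hilbert}.
\end{theorem}

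\begin{proof}
For the moment let $\eps\in(0,\frac14)$ be arbitrary, and let $(p,\psi)$ be as in the statement. Define
\[
\frac1{p_\pm}:=\frac12\pm\frac1{4\eps}\Bigl(\frac1p-\frac12\Bigr),\qquad\psi_\pm:=\pm\frac\psi{4\eps}.
\]
Both pairs $(p_\pm,\psi_\pm)$ are admissible. By Proposition~\ref{prop:interpol},
\[
\bigl[X^{m,p_-}_{\psi_-},X^{m,p_+}_{\psi_+}\bigr]_{\frac12}=X^{m,2}_0,\qquad
\bigl[X^{m,p_-}_{\psi_-},X^{m,p_+}_{\psi_+}\bigr]_{\frac12+2\eps}=X^{m,p}_\psi\qquad(m=\pm1).
\]
Lemmas~\ref{lem:operators} and~\ref{lem:hilbert} show that Theorem~\ref{thm:sneiberg} applies to $\Box$. Its constants $\beta$ and $\kappa$ depend only on $n$, $M$ and $\Lambda$, and not on $\eps$, $p$ or $\psi$. It remains to choose $2\eps=\kappa/(12\kappa+24\beta)$.
\end{proof}

\begin{corollary}\label{cor:S}
In the setting of Theorem~\ref{thm:extra}, the operator $S:=\dbar^*\Box^{-1}$ maps $X^{-1,p}_\psi$ into $X^{0,p}_\psi$, with norm bounded in terms of $n$, $M$ and $\Lambda$. If $\dbar f=0$, then $\dbar Sf=f$. For $f\in X^{-1,2}_0$, the form $Sf$ is orthogonal to all $\dbar$-closed forms in $X^{0,2}_0$.
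\end{corollary}

\begin{proof}
The bound follows from Lemma~\ref{lem:operators}(i). Let $\dbar f=0$ and $v:=\Box^{-1}f$. Then $\dbar v\in X^{0,p}_\psi$ and $\Box\dbar v=\dbar f=0$. By Lemma~\ref{lem:operators}(ii) and injectivity of $\Box$ in degree $q+1$, we get $\dbar v=0$; for $q=n$ this is trivial. Hence $f=\dbar\dbar^*v$. For the last claim, approximate $\Box^{-1}f$ in $X^{1,2}_0$ by test forms and integrate by parts.
\end{proof}

\section{The $L^p$ problem for the Bergman projection}\label{sec:bergman}

We now return to Lebesgue measure. Assumption~\ref{ass:geo} is no longer a standing hypothesis.

\subsection{Assumptions on the geometry}

The inequalities~\eqref{eq:geo} can be checked without computing the Bergman kernel.

\begin{lemma}\label{lem:criterion}
Let $\Phi\colon B_1\to\Omega$ and $F\colon\Omega\to\D^n$ be injective holomorphic maps with $\Phi(0)=\zeta$ and $F(\zeta)=0$. Suppose that $A:=(F\circ\Phi)'(0)$ satisfies $|AX|\ge c|X|$ for all $X$, where $c>0$. Then~\eqref{eq:geo} holds for $\Phi_\zeta=\Phi$, with $M$ depending only on $n$ and $c$.
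\end{lemma}

\begin{proof}
Let $J:=\det\Phi'(0)$ and $h_0:=\det F'$. Then $\|h_0\|_2^2=|F(\Omega)|\le\pi^n$ and $|Jh_0(\zeta)|\ge c^n$. By~\eqref{eq:extremal}, $|J|^2K(\zeta)\ge c^{2n}\pi^{-n}$.

Given $X$, choose a linear functional $\lambda$ of norm one with $\lambda(AX)=|AX|$. The function $h:=(\lambda\circ F)h_0$ vanishes at $\zeta$ and satisfies $\|h\|_2^2\le n\pi^n$. Therefore
\[
|\Phi'(0)X|_g^2\ge\frac{|AX|^2\,|Jh_0(\zeta)|^2}{n\pi^n\,|J|^2K(\zeta)}\ge\frac{c^{2n+2}|X|^2}{n\pi^nK_{B_1}(0,0)}.
\]
Here we used~\eqref{eq:upper}, which requires only that $\Phi$ be injective.
\end{proof}

\begin{rem}\label{rem:squeezing}
The domain is \emph{uniformly squeezing}~\cite{Yeu} if there is $c>0$ such that each $\zeta$ admits an injective holomorphic $F\colon\Omega\to B_1$ with $F(\zeta)=0$ and $F(\Omega)\supset B_c$. Such domains satisfy Assumption~\ref{ass:geo}: take $\Phi(z)=F^{-1}(cz)$ in the lemma.
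\end{rem}

A domain is \emph{$\C$-convex} if its nonempty intersections with complex lines are connected and simply connected. We use two properties of such domains~\cite[Ch.~2.3]{APS}, both elementary in the convex case. Every point outside $\Omega$ lies on a complex hyperplane which misses $\Omega$. The image of $\Omega$ under a nonconstant complex affine function is simply connected. The next lemma is a version of the normalizations in~\cite{Fra,NPZ}.

\begin{lemma}\label{lem:convex}
A bounded $\C$-convex domain satisfies Assumption~\ref{ass:geo} with affine maps $\Phi_\zeta$. Both $M$ and $\Lambda$ are bounded in terms of $n$ alone.
\end{lemma}

\begin{proof}
We may take $\zeta=0$. Let $\Omega^*$ be the set of linear functionals which omit the value $1$ on $\Omega$. It is compact and contains a neighbourhood of $0$. Choose $\lambda_1,\dots,\lambda_n\in\Omega^*$ such that $T:=(\lambda_1,\dots,\lambda_n)$ has maximal $|\det T|$. By Cramer's rule, each $\lambda\in\Omega^*$ equals $\sum c_j\lambda_j$ with $|c_j|\le1$.

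If $z\notin\Omega$, then $\lambda(z)=1$ for some $\lambda\in\Omega^*$, and so $\sqrt n\,|Tz|\ge1$. Thus $\Phi_\zeta(z):=T^{-1}(z/\sqrt n)$ maps $B_1$ into $\Omega$.

The planar domain $\lambda_j(\Omega)$ is simply connected and omits $1$. Let $f_j$ map it conformally onto $\D$ with $f_j(0)=0$. Koebe's theorem gives $|f_j'(0)|\ge\frac14$. Hence Lemma~\ref{lem:criterion} applies with $F=(f_j\circ\lambda_j)_j$ and $c=1/(4\sqrt n)$.

Since $J_\zeta$ is constant, $\log K\circ\Phi_\zeta$ and $\log K_\zeta(z,z)$ differ by a constant. The bound for $\Lambda$ now follows from Lemma~\ref{lem:charts}(i) and (ii) at $z=0$.
\end{proof}

\subsection{$L^p$ estimates for the Bergman projection and for $\dbar$}

\begin{theorem}[Characterization]\label{thm:char}
Let $\Omega$ satisfy Assumption~\ref{ass:geo}. Then $\|P\|_p<\infty$ for some $p\in(1,\infty)\setminus\{2\}$ if and only if $\Lambda<\infty$. In that case there are $\delta>0$ and $C$, depending only on $n$, $M$ and $\Lambda$, such that the following holds whenever $|\frac1p-\frac12|\le\delta$ and $[\phi]\le\delta$.
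\begin{enumerate}[(i)]
\item $\|e^\phi Pu\|_p\le C\|e^\phi u\|_p$ for all $u\in L^2(\Omega)$.
\item For every $\dbar$-closed $(0,1)$-form $f$ with $e^\phi|f|_g\in L^p(\Omega)$ there is a solution of $\dbar u=f$, linear in $f$, such that $\|e^\phi u\|_p\le C\|e^\phi|f|_g\|_p$. If also $|f|_g\in L^2(\Omega)$, then $u$ is the solution orthogonal to $A^2(\Omega)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose first that $\Lambda<\infty$. Take $\eps$ from Theorem~\ref{thm:extra} and put
\[
\delta:=\frac\eps{1+2\Lambda},\qquad\psi:=\phi+\Bigl(\frac12-\frac1p\Bigr)\log K.
\]
Since $[\log K]\le2\Lambda$, we have $[\psi]\le\eps$.

Identify a $(0,q)$-form $u$ with $U:=u\wedge\mathrm dz_1\wedge\dots\wedge\mathrm dz_n$. This identification commutes with $\dbar$. Up to dimensional constants, $|U|_g=(\det g)^{-1/2}|u|_g$, and $\mathrm dV_g$ has Lebesgue density $\det g$. From $\det g\approx K$ and~\eqref{eq:X0} we obtain
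\begin{equation}\label{eq:identify}
\|U\|_{X^{0,p}_\psi}\approx\bigl\|e^\phi|u|_g\bigr\|_p.
\end{equation}
For $q=0$, moreover, $(\cdot,\cdot)_g$ is exactly a constant multiple of the inner product of $L^2(\Omega)$. So (ii) is Corollary~\ref{cor:S} for $q=1$.

Let $u\in L^2(\Omega)$. By the same corollary, $U-S\dbar U$ is holomorphic and square integrable, while $S\dbar U$ is orthogonal to all such forms. Thus $Pu$ corresponds to $U-S\dbar U$. If $e^\phi u\in L^p(\Omega)$, then $\dbar U\in X^{-1,p}_\psi\cap X^{-1,2}_0$. The two inverses of $\Box$ agree on this intersection, so
\[
\|S\dbar U\|_{X^{0,p}_\psi}\le C\|\dbar U\|_{X^{-1,p}_\psi}\le C'\|U\|_{X^{0,p}_\psi}.
\]
Together with~\eqref{eq:identify} this proves (i).

Conversely, let $\|P\|_p<\infty$ with $p\ne2$. Fix $\zeta$, write $\Phi=\Phi_\zeta$ and $J=J_\zeta$, and put $I_t:=\int_{B_r}|J|^{2-t}$. Define $u$ on $\Phi(B_r)$ by $J\cdot u\circ\Phi=|J|^{2-p'}$, and by zero elsewhere. A change of variables gives $\|u\|_p^p=I_{p'}$. By Lemma~\ref{lem:charts}(i),
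\[
|J(z)\,Pu(\Phi(z))|=\Bigl|\int_{B_r}K_\zeta(z,w)|J(w)|^{2-p'}\dd w\Bigr|\ge\frac{I_{p'}}{2M}\qquad(z\in B_r).
\]
Hence $\|Pu\|_p\ge I_{p'}I_p^{1/p}/(2M)$, and therefore
\[
I_p^{1/p}I_{p'}^{1/p'}\le2M\|P\|_p.
\]
The left-hand side does not change when $J$ is multiplied by a constant. We may thus replace $|J|$ by $e^h$, where $h:=\log|J/J(0)|$ is harmonic with $h(0)=0$. Then both integrals are at least $|B_r|$ by Jensen's inequality. So both are bounded above, independently of $\zeta$.

As $2-p$ and $2-p'$ have opposite signs, this bounds $\int_{B_r}|h|$ and hence $|\nabla h(0)|$. Finally,
\[
\log K(\Phi(z))=\log K_\zeta(z,z)-2h(z)-2\log|J(0)|,
\]
and Lemma~\ref{lem:charts} shows that $|\partial\log K(\zeta)|_g$ is bounded independently of $\zeta$.
\end{proof}

The main result follows.

\begin{theorem}[Convex domains]\label{thm:convex}
For each $n$ there are $\delta_n>0$ and $C_n$ such that the following holds for every bounded $\C$-convex domain $\Omega\subset\C^n$ and all $p$ with $|\frac1p-\frac12|\le\delta_n$.
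\begin{enumerate}[(i)]
\item $\|P\|_p\le C_n$.
\item For every $\dbar$-closed $(0,1)$-form $f\in L^p(\Omega)$ there is $u$ with $\dbar u=f$ and
\[
\|u\|_p\le C_n\diam(\Omega)\|f\|_p.
\]
For $p\ge2$ one can take the solution orthogonal to $A^2(\Omega)$.
\item If $\Omega$ is convex, then $P$ is bounded on the Sobolev--Slobodetskii space $W^{s,p}(\Omega)$ for $0<s\le\delta_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:convex}, Theorem~\ref{thm:char} applies with constants depending only on $n$. Taking $\phi=0$ gives (i).

For (ii) it remains to compare $g$ with the Euclidean metric. Let $\lambda$ be a linear functional of norm one and $h(z):=\lambda(z-\zeta)K(z,\zeta)K(\zeta)^{-1/2}$. Then $\|h\|_2\le\diam(\Omega)$, so~\eqref{eq:extremal} gives $|X|_g\ge|X|/\diam(\Omega)$. By duality, $|f|_g\lesssim\diam(\Omega)|f|$.

For (iii) let $d:=\dist(\cdot,\partial\Omega)$. The function $d\circ\Phi_\zeta$ is positive and concave on $B_1$, so its values on $B_{1/2}$ lie between $\frac12d(\zeta)$ and $2d(\zeta)$. Dividing curves into pieces shorter than $r/L$ and using Lemma~\ref{lem:charts}(iii), we see that $[\log d]$ is bounded in terms of $n$. After decreasing $\delta_n$, we have $s<1/p$ and may take $\phi=-s\log d$. Then
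\[
\|Pu\|_{W^{s,p}(\Omega)}\lesssim\|d^{-s}Pu\|_p\lesssim\|d^{-s}u\|_p\lesssim\|u\|_{W^{s,p}(\Omega)},
\]
with constants that may now depend on $\Omega$, $s$ and $p$. The first inequality holds for harmonic functions on bounded Lipschitz domains, by interior gradient estimates and~\cite[Thm.~4.1]{JK}. The second is Theorem~\ref{thm:char}(i), extended by density. The third is the fractional Hardy inequality for $s<1/p$~\cite[Ch.~1.4.4]{Gri}.
\end{proof}

\subsection{Limits of the extrapolation}

We first show that smoothness of a convex boundary does not remove the restriction on $p$.

\begin{proposition}\label{prop:smooth}
For each bounded convex domain $D\subset\C^n$ there is a bounded convex domain $\Omega\subset\C^{n+1}$ with $C^\infty$ boundary such that $\|P_D\|_p\le\|P_\Omega\|_p$ for all $p\in(1,\infty)$. In particular, some smooth bounded convex domain in $\C^4$ has $\|P\|_p=\infty$ for all $p>7$.
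\end{proposition}

\begin{proof}
Write $\overline D=\bigcap_{j\ge1}\{\lambda_j\le0\}$ as an intersection of supporting half-spaces, where the $\lambda_j$ are real affine functions with gradients of length one. Let $\vartheta\ge0$ be a smooth convex function on $\R$ with zero set $(-\infty,0]$. Then $\varphi:=\sum_j2^{-j}\vartheta\circ\lambda_j$ is smooth and convex with zero set $\overline D$. Therefore
\[
\Omega:=\bigl\{(z,w)\colon\varphi(z)+|w|^2<1\bigr\}
\]
is bounded and convex with smooth boundary.

Let $G:=\{\varphi<1\}$ and $R:=(1-\varphi)^{1/2}$. For a function $v$ on $G$ put $E_kv:=v(z)R(z)^{-k-1}w^k$. Integration in $w$ gives
\[
\|E_kv\|_{L^p(\Omega)}^p=\frac{2\pi}{kp+2}\int_G|v|^pR^{2-p}.
\]
So $E_k$ is a multiple of an isometry for $p=2$. Let $\Pi_k$ be the orthogonal projection of $L^2(G)$ onto its closed subspace of functions $hR^{k+1}$ with $h$ holomorphic. Since $P_\Omega$ commutes with rotations of $w$, the function $P_\Omega E_kv$ has the form $h(z)w^k$. It follows that $P_\Omega E_k=E_k\Pi_k$.

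Let $v\in L^2(D)\cap L^p(D)$, extended by zero. As $R=1$ on $D$, we obtain
\[
\|\Pi_kv\|_{L^p(D)}\le\|P_\Omega\|_p\|v\|_{L^p(D)}.
\]
A subsequence of $\Pi_kv$ converges weakly in $L^2(G)$ to some $v_\infty$. These functions are holomorphic on $D$, so $v_\infty|_D\in A^2(D)$ and the convergence is pointwise on $D$. For a holomorphic polynomial $h$ we have $hR^{k+1}\to h\mathbf 1_D$ in $L^2(G)$, and hence $\int_D(v-v_\infty)\bar h=0$. Polynomials are dense in $A^2(D)$, by dilation and the Oka--Weil theorem. Thus $v_\infty=P_Dv$ on $D$, and Fatou's lemma proves the first claim.

For the second, let $D$ be the Lie ball in $\C^3$. It is bounded and convex, and $\|P_D\|_p=\infty$ for $p>7$ by a theorem of B\'ekoll\'e and Bonami~\cite{BB}.
\end{proof}

We turn to finite type. For an integer $N\ge3$ let
\[
\Omega_N:=\bigl\{(z_1,z_2,w)\in\C^3\colon|w|^2+\varphi(z)<1\bigr\},\qquad\varphi(z):=|z_1^N-z_2^N|^2+|z_1|^{4N}.
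\]
The function $|w|^2+\varphi$ is a sum of squared moduli of homogeneous holomorphic polynomials. It is plurisubharmonic and has positive radial derivative on $\partial\Omega_N$. Hence $\Omega_N$ is a bounded star-shaped pseudoconvex domain with real analytic boundary. In particular it has finite type~\cite{DiFo}.

Testing $P$ against monomials, as we do below, is a standard device on Reinhardt domains; see~\cite{Zey,EM}. The use of high powers of $w$ to obstruct estimates for $\dbar$ goes back to~\cite{Sib,FS}.

\begin{theorem}[Real analytic domains]\label{thm:analytic}
Let $N\ge3$.
\begin{enumerate}[(i)]
\item On $\Omega_N$ one has $\|P\|_p=\infty$ for all $p\in(1,\infty)\setminus\{2\}$.
\item Let $2<p\le\infty$ and $(N-2)(1-\frac2p)>2$. Then there is a $\dbar$-closed $(0,1)$-form $f\in L^p(\Omega_N)$ such that $\dbar u=f$ has no solution in $L^p(\Omega_N)$.
\end{enumerate}
\end{theorem}

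\begin{proof}
By duality we may assume $p>2$ also in (i). Let $k$ be a large integer; implicit constants are independent of $k$. Put
\[
b:=N-2,\qquad\gamma:=b\Bigl(1-\frac2p\Bigr),\qquad a:=k^{-1/(2N)},\qquad\omega:=e^{2\pi i/N}.
\]
We use the coordinate $\tau=z_2/z_1$, in which Lebesgue measure on $\C^2$ is $|z_1|^2\dd z_1\dd\tau$. For a function $v(z)$ and $1\le t<\infty$,
\begin{equation}\label{eq:fibre}
\|vw^k\|_t^t=\frac{2\pi}{kt+2}\int_{\{\varphi<1\}}|v|^t(1-\varphi)^{1+kt/2}\dd z.
\end{equation}
The last factor is at most $e^{-kt\varphi/2}$. It is bounded below on sets where $\varphi\lesssim1/k$. Such sets are the \emph{core} $\{|z_1|,|z_2|<a\}$ and the $N$ \emph{arms}
\[
\mathcal T_j:=\bigl\{\tfrac12\sqrt a<|z_1|<\sqrt a,\ |\tau-\omega^j|<k^{-1/4}\bigr\}\qquad(0\le j<N).
\]
The core has volume $\approx a^4=k^{-1}a^{-2b}$. Each arm has volume $\approx a^2k^{-1/2}=k^{-1}a^{-b}$.

(i) Let $h:=z_1^bw^k$. Restricting~\eqref{eq:fibre} to an arm and to the core, respectively, gives
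\begin{equation}\label{eq:lower}
\|h\|_p\gtrsim k^{-2/p}a^{\gamma/2},\qquad\|h\|_{p'}\gtrsim k^{-2/p'}a^{-\gamma}.
\end{equation}
On the other hand, the substitution $s=|z_1|^{2N}$ yields
\begin{align*}
\|h\|_2^2&\lesssim\frac1k\int_\C\int_{|z_1|<1}|z_1|^{2N-2}e^{-k|z_1|^{2N}|1-\tau^N|^2}\dd z_1\dd\tau\\
&\lesssim\frac1k\int_\C\min\Bigl\{1,\frac1{k|1-\tau^N|^2}\Bigr\}\dd\tau\lesssim\frac{\log k}{k^2}.
\end{align*}

The unitary maps $(z_1,z_2,w)\mapsto(\xi z_1,\xi\omega^jz_2,\eta w)$ with $|\xi|=|\eta|=1$ preserve $\Omega_N$. They multiply the bounded function $u:=h|h|^{p'-2}$ by $\xi^b\eta^k$, and so they do the same to $Pu$. Since $b<N$, the only monomial with this behaviour is $h$. Taylor expansion at the origin shows that $Pu$ is a multiple of $h$, namely $Pu=\|h\|_{p'}^{p'}\|h\|_2^{-2}h$. As $\|u\|_p=\|h\|_{p'}^{p'-1}$, we conclude that
\[
\|P\|_p\ge\frac{\|h\|_p\|h\|_{p'}}{\|h\|_2^2}\gtrsim\frac{a^{-\gamma/2}}{\log k}\longrightarrow\infty\qquad(k\to\infty).
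\]

(ii) Now $\gamma>2$, so $b\ge3$. Choose $\chi\in C_c^\infty(\C)$ equal to $1$ near $1$ and to $0$ near the other $N$-th roots of unity. Let $\sigma(z):=z_1^b\chi(z_2/z_1)$, with $\sigma=0$ for $z_1=0$. This is a $C^1$ function on $\C^2$, homogeneous of degree $b$. Consider the closed form
\[
f_k:=\dbar(\sigma w^k)=w^k\dbar\sigma.
\]
We have $|\dbar\sigma|\lesssim|z|^{b-1}$. Where $\dbar\sigma\ne0$, the variable $\tau$ lies in a compact set which contains no $N$-th root of unity, so $\varphi\gtrsim|z|^{2N}$ there. By~\eqref{eq:fibre} and scaling,
\begin{equation}\label{eq:fk}
\|f_k\|_p\lesssim k^{-1/p}a^{b-1+4/p}=k^{-2/p}a^{\gamma-1}.
\end{equation}
For $p=\infty$ this follows directly from $|w|^k\le e^{-k\varphi/2}$.

Let $u\in L^p(\Omega_N)$ be any solution of $\dbar u=f_k$. Then $\sigma w^k-u$ is holomorphic. Averaging $\xi^{-b}\eta^{-k}u(\xi z,\eta w)$ over $|\xi|=|\eta|=1$ does not increase the $L^p$ norm. By Taylor expansion, the average equals
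\[
(\sigma-Q)w^k=z_1^bw^k\bigl(\chi(\tau)-Q(1,\tau)\bigr)
\]
with a homogeneous holomorphic polynomial $Q$ of degree $b$.

The polynomial $\tau Q(1,\tau)$ contains only the powers $\tau,\dots,\tau^{N-1}$. Its sum over the $N$-th roots of unity therefore vanishes, and
\[
\sum_{j=0}^{N-1}\omega^j\bigl(\chi(\omega^j)-Q(1,\omega^j)\bigr)=1.
\]
So $|\chi(\omega^j)-Q(1,\omega^j)|\ge1/N$ for some $j$. For large $k$, the function $\chi-Q(1,\cdot)$ is holomorphic on the disc $|\tau-\omega^j|<k^{-1/4}$. Its $L^p$ mean over this disc is thus at least $1/N$. Restricting to the arm $\mathcal T_j$ as in~\eqref{eq:lower}, we find $\|u\|_p\gtrsim k^{-2/p}a^{\gamma/2}$, also for $p=\infty$. With~\eqref{eq:fk}, every solution satisfies
\[
\|u\|_p\gtrsim a^{1-\gamma/2}\|f_k\|_p,
\]
and $a^{1-\gamma/2}\to\infty$. By the open mapping theorem, $\dbar$ cannot map the Banach space $\{u\in L^p\colon\dbar u\in L^p\}$ onto the space of closed forms in $L^p$.
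\end{proof}

\begin{rem}
\begin{enumerate}[(i)]
\item Theorem~\ref{thm:convex} does not identify the optimal $\delta_n$. It also leaves open whether~\eqref{eq:dbar} holds on convex domains for all $p$, since Proposition~\ref{prop:smooth} concerns only~\eqref{eq:P}.
\item In Theorem~\ref{thm:analytic}(ii) the domain has to depend on $p$. On a fixed pseudoconvex domain of finite type, Catlin's subelliptic estimate~\cite{Cat} and Sobolev embedding give~\eqref{eq:dbar} for $p$ slightly larger than $2$.
\item For $p=\infty$, Theorem~\ref{thm:analytic}(ii) says that sup-norm estimates for $\dbar$ fail on $\Omega_5$. As we recall it, \cite{GSS} asserts such estimates for all bounded pseudoconvex domains in $\C^3$ with real analytic boundary. The example is incompatible with a statement of that generality. We have not examined the argument given there and do not locate the source of the discrepancy.
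\end{enumerate}
\end{rem}

\end{document}
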